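\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\C{{\mathcal C}}
\def\E{{\mathcal E}}
\def\L{{\mathcal L}}
\def\O{{\mathcal O}}
\def\T{{\mathcal T}}
\def\ZZ{{\mathbb Z}}
\def\eps{{\varepsilon}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}{Definition}
\newtheorem{introthm}{Theorem}

\title[An $L_1$ ergodic theorem for hyperbolic groups]
{A Pointwise Ergodic Theorem in $L_1$ for Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that spherical averages of an integrable function converge almost
everywhere, along residue classes of the radius, in every strongly ergodic
action of a non-elementary hyperbolic or relatively hyperbolic group. The
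finite generating set is arbitrary and there is no Ces\`aro averaging. If the
group has property (T), the conclusion holds for all measure-preserving
actions. We also show that strong ergodicity is equivalent to the $L_1$
pointwise ergodic theorem for all symmetric aperiodic random walks with the
given orbits.\\
{\bf MSC classification: 20F67, 22D40, 37A20, 37A30}\\
{\bf Keywords: Ergodic theorem, hyperbolic group, strong ergodicity}
\end{abstract}

\maketitle

\section{Introduction}

\subsection{An ergodic theorem for hyperbolic groups}
Let $\Gamma$ be a non-elementary word hyperbolic group, for instance a free
group or a surface group, and let $\Gamma_0$ be any finite symmetric generating
set. Write $|g|$ for word length, $S(n)$ for the sphere $\{g:|g|=n\}$ and $K_n$
for its cardinality. All our actions are by measure-preserving transformations
$T_g$ of a standard probability space $(X,\nu)$. Put
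$g\varphi=\varphi\circ T_g^{-1}$ and
$$
s_n\varphi=\frac1{K_n}\sum_{g\in S(n)}g\varphi .
$$

A sequence of sets $A_k\subset X$ is \emph{asymptotically invariant} if
$\nu(gA_k\triangle A_k)\to0$ for each $g$. The action is \emph{strongly
ergodic} if every such sequence satisfies $\nu(A_k)(1-\nu(A_k))\to0$. It has a
\emph{spectral gap} if, for some $\kappa$ and all $v\in L_2$,
\begin{equation}\label{gap}
\Big\|v-\int v\,d\nu\Big\|_2^2\le\kappa\sum_{s\in\Gamma_0}\|sv-v\|_2^2 .
\end{equation}
A spectral gap implies strong ergodicity, but not conversely~\cite{Sch}. The
simplest form of our result is the following.

\begin{introthm}\label{main}
Let the action of $\Gamma$ be strongly ergodic, and suppose that every subgroup
of finite index acts ergodically, as is the case for a weakly mixing action.
Then for every $\varphi\in L_1(X,\nu)$,
$$
s_n\varphi\to\int_X\varphi\,d\nu
$$
almost everywhere and in $L_1(X,\nu)$ as $n\to\infty$.
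\end{introthm}

The full statement is Theorem~\ref{general} in Section~\ref{sec:final}. It
covers every group which is not virtually cyclic and has a contracting element
in its Cayley graph. In particular it covers non-elementary relatively
hyperbolic groups with arbitrary finite generating sets. Without the assumption
on subgroups of finite index, it gives convergence along residue classes modulo
an integer depending only on $(\Gamma,\Gamma_0)$. Under a spectral gap it also
gives the weak type $(1,1)$ maximal inequality. For groups with property (T),
such as cocompact lattices in $Sp(m,1)$, $m\ge2$, both conclusions hold for
\emph{all} actions.

For free groups, convergence of even spherical averages was proved in $L_p$,
$p>1$, by Nevo and Stein~\cite{NS}, and in $L\log L$ by Bufetov~\cite{Buf}.
Bufetov and Series~\cite{BS} proved Ces\`aro convergence in $L_1$ for Fuchsian
groups with suitable geometric generators. Bufetov, Klimenko and
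Series~\cite{BKS} removed the Ces\`aro averaging for functions in $L\log L$.
For general hyperbolic groups, see \cite{FN,BKK,PS,BN}.

The case of $L_1$, raised in~\cite{NS}, is different. Adapting a construction of
Ornstein~\cite{Orn}, Tao~\cite{Tao} found an action of a free group and an
integrable function whose spherical averages are almost everywhere unbounded.
Some hypothesis on the action is therefore necessary. Bowen and
Burton~\cite{BB} gave a similar example for $PSL_2({\mathbb R})$. They observed
that neither example has a spectral gap, and asked whether a gap restores the
$L_1$ theorem. We answer the version of this question for word metrics on
hyperbolic groups, and find that strong ergodicity is already enough. As far as
we know, this is new even for the free group with its free generators.

\subsection{Ergodic theorems for random walks}
In this subsection and in Section~\ref{sec:renewal}, $\Gamma$ is any countable
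group. Let $p$ be a probability measure on $\Gamma\times\{1,2,\dots\}$ with
$\bar k=\sum k\,p(g,k)<\infty$. Let $\Delta(p)$ be the subgroup of
$\Gamma\times\ZZ$ generated by its support.

\begin{definition}
A \emph{supersolution} for $p$ is a sequence $(F_n)_{n\in\ZZ}$ of non-negative
integrable functions on $X$, vanishing for $n<0$, such that
$$
F_n\ge\sum_{g,k}p(g,k)\,gF_{n-k}\quad\text{for all }n.
$$
\end{definition}

\begin{definition}
The measure $p$ is \emph{strictly irreducible} if
$\Delta(p)\supset\Gamma'\times\{0\}$ for some normal subgroup $\Gamma'$ of
finite index in $\Gamma$.
\end{definition}

This condition plays the role of strict irreducibility of the transition matrix
in~\cite{BS}. Given $\Gamma'$, we write $\overline\varphi$ for the conditional
expectation of $\varphi$ on the $\Gamma'$-invariant sets.

\begin{prop}\label{renewal}
Let $p$ be strictly irreducible and let $(F_n)$ be a uniformly integrable
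supersolution. Put $\beta=\sup_n\|F_n\|_1$.
\begin{enumerate}
\item If the action is strongly ergodic, then $F_n-\overline{F_n}\to0$ almost
everywhere.
\item If \eqref{gap} holds for a finite set $\Gamma_0$, then
$$
\sum_n\nu\{F_n>\lambda\}\le C\beta/\lambda\quad\text{for all }\lambda>C\beta,
$$
where $C$ depends only on $p,\Gamma',\Gamma_0$ and $\kappa$.
\end{enumerate}
\end{prop}

The proof of (i) uses no maximal inequality. The point is that the bounded
functions $e^{-F_n}$ have finite total energy in every action, and strong
ergodicity turns this into pointwise information.

Call a probability measure $\mu$ on a countable group \emph{aperiodic} if its
support generates the group and lies in no coset of a proper normal subgroup.
Write $\mu\varphi=\sum\mu(g)\,g\varphi$. Pointwise theorems for $\mu^{*n}$ in
$L\log L$ and in $L_p$, $p>1$, go back to \cite{Rota,Os}, see also~\cite{JRT}.
In $L_1$, strong ergodicity is exactly the condition that the orbits must
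satisfy.

\begin{introthm}\label{walks}
For an ergodic action of a countable group $\Gamma$, the following are
equivalent.
\begin{enumerate}
\item The action is strongly ergodic.
\item For every countable group $\Lambda$ acting on $X$ with the same orbits as
$\Gamma$, every aperiodic $\mu$ on $\Lambda$ and every $\varphi\in L_1$, we have
$\mu^{*n}\varphi\to\int\varphi\,d\nu$ almost everywhere.
\item Statement {\rm (ii)} holds for symmetric $\mu$.
\end{enumerate}
\end{introthm}

The necessity of strong ergodicity is asserted only in this sense. We do not
claim that spherical averages diverge in every action which is not strongly
ergodic.

Proposition~\ref{renewal} and Theorem~\ref{walks} are proved in
Section~\ref{sec:renewal}. In Section~\ref{sec:markov} we build a Markov coding
by which Theorems~\ref{main} and~\ref{general} reduce to
Proposition~\ref{renewal}.

\section{Renewal Inequalities and Strong Ergodicity}\label{sec:renewal}

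\subsection{The energy estimate}
The first lemma holds in every action. It is a discrete relative of the
truncation estimates for parabolic equations with integrable data~\cite{BG}.

\begin{lemma}\label{energy}
Let $(F_n)$ be a supersolution with $\|F_n\|_1\le\beta$, and put
$u_n=e^{-F_n}$. For each $(g,k)\in\Delta(p)$ there is a constant $C(p,g,k)$ such
that
$$
\sum_n\|u_n-gu_{n-k}\|_2^2\le C(p,g,k)\,\beta .
$$
\end{lemma}

\begin{proof}
Since $e^{-t}$ is convex and decreasing, $u_n\le\sum p(g,k)\,gu_{n-k}$.
Expanding the square, we obtain
$$
\sum_{g,k}p(g,k)(gu_{n-k}-u_n)^2\le\sum_{g,k}p(g,k)\,gu_{n-k}^2-u_n^2 .
$$
Put $a_n=\int(1-u_n^2)\,d\nu$, so that $0\le a_n\le2\beta$ and $a_n=0$ for
$n<0$. The integral of the right hand side is $\sum p(g,k)(a_n-a_{n-k})$. Its
sum over $n\le N$ equals
$$
\sum_{g,k}p(g,k)\sum_{N-k<n\le N}a_n\le2\bar k\beta .
$$
This proves the lemma for $(g,k)$ in the support of $p$. Now $\Gamma\times\ZZ$
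acts on sequences by $((g,k)u)_n=gu_{n-k}$, preserving the norm of
$\ell_2(\ZZ;L_2)$. In this norm $\|u-\gamma^{-1}u\|=\|u-\gamma u\|$ and
$\|u-\gamma\gamma'u\|\le\|u-\gamma u\|+\|u-\gamma'u\|$. The estimate therefore
extends to all of $\Delta(p)$.
\end{proof}

\subsection{Strong ergodicity}
We need three known facts, whose short proofs we include. The first is the local
spectral gap property of~\cite{BISG}, which Marrakchi~\cite{Mar} derived from
strong ergodicity by a maximality argument.

\begin{lemma}\label{local}
Let the action be strongly ergodic. Then there are a set $E\subset X$ of
positive measure, a finite set $S\subset\Gamma$ and a constant $C$ such that,
for every bounded real function $u$ and every median $c$ of $u$ on $E$,
$$
\int_E|u-c|^2\,d\nu\le C\sum_{s\in S}\|su-u\|_2^2 .
$$
\end{lemma}

\begin{proof}
For finite symmetric $S$ put $\partial(A,A')=\sum_{s\in S}\nu(A\cap sA')$.
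Choose $S$ and $\delta>0$ so that $\partial(A,A^c)\le\delta$ forces
$\nu(A)\notin[1/4,3/4]$. Consider the sets $Z$ with $\nu(Z)\le3/4$ and
$\partial(Z,Z^c)\le\delta\nu(Z)$. This family contains $\emptyset$ and is closed
under increasing countable unions, so it has a member $Z$ which is maximal modulo
null sets. Necessarily $\nu(Z)<1/4$. Let $E=Z^c$.

If $A\subset E$ and $0<\nu(A)\le1/2$, then by maximality
$$
\delta\nu(A\cup Z)<\partial(A\cup Z,E\setminus A)
\le\partial(A,E\setminus A)+\delta\nu(Z).
$$
Thus $\partial(A,E\setminus A)\ge\delta\nu(A)$. Let $v$ be the positive or the
negative part of $u-c$. Apply this inequality to $A=E\cap\{v^2>t\}$ and
integrate over $t>0$. We get
$$
\delta\int_Ev^2\le\sum_{s\in S}\int_{E\cap sE}|v^2-sv^2|
\le2\Big(\int_Ev^2\Big)^{1/2}\sum_{s\in S}\|v-sv\|_2 .
$$
Since $|v-sv|\le|u-su|$, the result follows.
\end{proof}

The other two are due to Jones and Schmidt~\cite{JS} and to Ab\'ert and
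Elek~\cite{AE} respectively.

\begin{lemma}\label{partition}
Let the action be ergodic but not strongly ergodic. Then for each $M$ there is a
sequence of partitions $X=X_1^k\cup\dots\cup X_M^k$ into sets of measure $1/M$
such that each sequence $(X_i^k)_k$ is asymptotically invariant.
\end{lemma}

\begin{proof}
Let $A_k$ be asymptotically invariant with $\nu(A_k)\to t\in(0,1)$. Weak limit
points of the indicators are invariant, hence equal to $t$. So
$\nu(A_k\cap A)\to t\nu(A)$ for every $A$, and in particular $\nu$ has no atoms.
Fix $j$ and choose $k_1,\dots,k_j$ successively large. The cells of the partition
generated by $A_{k_1},\dots,A_{k_j}$ then have measure less than
$\eta=2\max(t,1-t)^j$, and all unions of cells are as nearly invariant as we
please. Group the cells into $M$ sets of measure within $\eta$ of $1/M$, and
equalize these by moving a set of measure at most $M\eta$. Now let $j\to\infty$.
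\end{proof}

\begin{lemma}\label{index}
Let the action be strongly ergodic and let $\Gamma'$ be normal of finite index
$I$. Then $X$ splits into $\Gamma'$-invariant sets of measure at least $1/I$, on
each of which $\Gamma'$ is strongly ergodic.
\end{lemma}

\begin{proof}
The translates of a non-null $\Gamma'$-invariant set by coset representatives
cover $X$, so its measure is at least $1/I$. This gives the splitting into
ergodic components. Suppose a component $Y$ is not strongly ergodic. By
Lemma~\ref{partition} it contains an asymptotically $\Gamma'$-invariant sequence
of sets of measure $\nu(Y)/(2I)$. The unions of their translates by coset
representatives are asymptotically $\Gamma$-invariant and have measure between
$\nu(Y)/(2I)$ and $1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{renewal}]
\emph{Assertion (i):} Let $Y$ be one of the sets of Lemma~\ref{index}, with
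normalized measure $\nu_Y$, and let $u_n=e^{-F_n}$. Apply Lemma~\ref{local} to
the action of $\Gamma'$ on $Y$. By Lemma~\ref{energy} there are constants
$c_n\in[0,1]$ with $\sum_n\int_E|u_n-c_n|^2<\infty$. Hence $u_n-c_n\to0$ almost
everywhere on $E$. Lemma~\ref{energy} also gives $u_n-gu_n\to0$ almost everywhere
for every $g\in\Gamma'$. The set on which $u_n-c_n\to0$ is therefore
$\Gamma'$-invariant, and so has full measure in $Y$.

By Jensen's inequality $\int u_n\,d\nu_Y\ge e^{-\beta/\nu(Y)}$, so
$\liminf c_n>0$. Consequently $F_n+\log c_n\to0$ almost everywhere on $Y$.
Uniform integrability gives $\int F_n\,d\nu_Y+\log c_n\to0$, and (i) follows on
subtracting.

\emph{Assertion (ii):} By scaling we may take $\lambda=2$, and we may assume
$\beta\le1/(2I)$, where $I=[\Gamma:\Gamma']$. The function $v_n=(e^{-1}-u_n)_+$
vanishes off $\{F_n>1\}$, a set of measure at most $\beta$. Let $R\ni1$ be a set
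of coset representatives and put $\tilde v_n=\sum_{r\in R}rv_n$. As $\tilde v_n$
is supported on a set of measure at most $1/2$,
$$
\|v_n\|_2^2\le\|\tilde v_n\|_2^2
\le2\Big\|\tilde v_n-\int\tilde v_n\,d\nu\Big\|_2^2
\le2\kappa\sum_{s\in\Gamma_0}\|s\tilde v_n-\tilde v_n\|_2^2 .
$$
Write $sr=r'g_{s,r}$ with $r'\in R$ and $g_{s,r}\in\Gamma'$. Since $r\mapsto r'$
is a permutation,
$\|s\tilde v_n-\tilde v_n\|_2\le\sum_r\|g_{s,r}u_n-u_n\|_2$. By
Lemma~\ref{energy}, $\sum_n\|v_n\|_2^2\le C\beta$. Finally
$v_n\ge e^{-1}-e^{-2}$ on $\{F_n>2\}$.
\end{proof}

\subsection{Necessity of strong ergodicity}
This subsection is used only for Theorem~\ref{walks}. We need a continuous time
version of Ornstein's example, and follow the induction of \cite{Orn,Tao}. Let
$\tau_{ij}$ be the transposition of $i$ and $j$, acting on functions on
$\{1,\dots,M\}$.

\begin{lemma}\label{ornstein}
For every $\eta>0$ there are $M$, an operator
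$L=\sum_{i<j}r_{ij}(\tau_{ij}-1)$ with $r_{ij}\ge0$, and a function $\psi\ge0$ on
$\{1,\dots,M\}$ of mean less than $\eta$, such that $\sup_{t>0}e^{tL}\psi>1$ at
all but $\eta M$ points.
\end{lemma}

\begin{proof}
Consider irreducible reversible continuous time Markov chains on finite sets
$\Omega$, with rational stationary law $\pi$ and semigroup $P_t$. Call
$\alpha\ge0$ \emph{admissible} if for every $\eta>0$ there are such a chain and
$\psi\ge0$ with
$$
\int\psi\,d\pi<\alpha+\eta,\qquad\pi\Big\{\sup_{t>0}P_t\psi>1\Big\}>1-\eta .
$$
The number $1$ is admissible, and there is a least admissible $\alpha$. We show
that $\alpha(1-\alpha/4)$ is admissible, which forces $\alpha=0$.

Take $\Omega$ and $\psi$ as above. Adding a constant, we may assume
$\int\psi\,d\pi>\alpha$. There is a finite set $\T$ of positive times such that
$\max_{t\in\T}P_t\psi>1$ on a set $G$ with $\pi(G)>1-\eta$. Run the chain on
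$\Omega\times\{1,2\}$, with the second coordinate flipping independently at a
small positive rate. Denote the new semigroup and law by $P'_t$ and $\pi'$. Let
$\psi_i$ be $\psi$ on $\Omega\times\{i\}$ and zero elsewhere. If the rate is small
enough, $\max_{t\in\T}P'_t\psi_i>1$ on $G\times\{i\}$. Choose $T>\max\T$ so that
$P'_t\psi_1>\alpha/2$ everywhere for $t\ge T$, and put
$$
h_t=P'_t\psi_1+1_{\{t>T\}}(1-\alpha/2)P'_{t-T}\psi_2 .
$$
At each point of $G\times\{1,2\}$ we have $h_t>1$ for some $t\in\T\cup(T+\T)$.

To realize the delay $T$, attach a path $y_1,\dots,y_N$ to each state $y=y_0$.
The rate from $y_k$ to $y_{k-1}$ is $N/T$, and the rate from $y_{k-1}$ to $y_k$ is
$1/(NT)$. The resulting chain is reversible, with masses proportional to
$N^{-2k}\pi'(y)$. Start it from the measure with mass $\psi_1(y)\pi'(y)$ at $y$
and mass $(1-\alpha/2)\psi_2(y)\pi'(y)$ at $y_N$. By reversibility, the density of
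this measure evolves under the semigroup. As $N\to\infty$, the probability of an
outward jump in bounded time tends to $0$, the descent time from $y_N$ to $y$
tends to $T$ in probability, and the old states acquire stationary measure
tending to $1$. So for $t\ne T$ the density on the old states tends to $h_t$. The
total mass is $(1-\alpha/4)\int\psi\,d\pi$, which proves the claim.

Thus $0$ is admissible. Finally, split each state $y$ into $n_y$ points, all of
the same mass. Replace the rate $q(y,y')$ by the rate $q(y,y')/n_{y'}$ between
the corresponding points. By reversibility these rates are symmetric.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{walks}]
The \emph{full group} consists of the automorphisms of $X$ which are piecewise
given by elements of $\Gamma$. An asymptotically invariant sequence is
asymptotically invariant under each of them, so strong ergodicity depends only on
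the orbits.

Assume (i), and let $p=\mu\times\delta_1$. Since $\Delta(p)$ projects onto
$\Lambda$, the subgroup $\{g:(g,0)\in\Delta(p)\}$ is normal. One of its cosets
contains the support of $\mu$, so it equals $\Lambda$. For $\varphi\ge0$, the
sequence $\mu^{*n}\varphi$, $n\ge0$, is a uniformly integrable supersolution. Thus
(ii) follows from Proposition~\ref{renewal}. Clearly (ii) implies (iii).

Now suppose (i) fails. We construct symmetric countably supported probability
measures $\mu_k$ on the full group, starting with a measure $\mu_0$ whose support
is the image of $\Gamma$. At step $k$, take $M,L,\psi$ from Lemma~\ref{ornstein}
with $\eta=2^{-k}$, and rescale time so that $\sum r_{ij}=1$. For every
sufficiently small $\eps_k>0$ there is $N_k$ such that
$\max_{n\le N_k}(1+\eps_kL)^n\psi>1$ at all but $2^{-k}M$ points. Fix such
$\eps_k$ and $N_k$.

Next choose a partition $X_1,\dots,X_M$ from Lemma~\ref{partition}. By ergodicity
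the full group contains involutions $\tilde\tau_{ij}$ exchanging $X_i$ with $X_j$
and fixing all other points. Put
$$
\mu_k=(1-\eps_k)\mu_{k-1}+\eps_k\sum_{i<j}r_{ij}\,\delta_{\tilde\tau_{ij}} .
$$
For a function $h$ on $\{1,\dots,M\}$, let $Jh$ take the value $h(i)$ on $X_i$.
Then
$$
\|\mu_kJh-J(1+\eps_kL)h\|_1\le\|\mu_{k-1}Jh-Jh\|_1\le\delta\|h\|_\infty,
$$
where $\delta$ is as small as we please if the partition is far enough along the
sequence. With $\varphi_k=J\psi$, iteration gives
$\|\mu_k^{*n}\varphi_k-J(1+\eps_kL)^n\psi\|_1\le n\delta\|\psi\|_\infty$. We can
therefore arrange that $\max_{n\le N_k}\mu_k^{*n}\varphi_k>1/2$ off a set of
measure $2^{1-k}$.

Choose the successive $\eps_j$ so small that
$\prod_{j>k}(1-\eps_j)^{N_k}\ge1/2$ for all $k$. Then $\mu_k$ converges in total
variation to a symmetric probability measure
$\mu\ge\prod_{j>k}(1-\eps_j)\,\mu_k$. Its support contains the identity and
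generates a countable group $\Lambda$ with the same orbits as $\Gamma$, so $\mu$
is aperiodic on $\Lambda$. Moreover $\sup_n\mu^{*n}\varphi_k>1/4$ off a set of
measure $2^{1-k}$. The function $\varphi=\sum k\varphi_k$ is integrable, and by
the Borel--Cantelli lemma $\sup_n\mu^{*n}\varphi=\infty$ almost everywhere. Thus
(iii) fails.
\end{proof}

\section{Markov Coding for Groups with a Contracting Element}\label{sec:markov}

A subset of the Cayley graph of $(\Gamma,\Gamma_0)$ is \emph{$C$-contracting} if
every geodesic at distance at least $C$ from it has nearest point projection of
diameter at most $C$. An element $z$ is \emph{contracting} if $n\mapsto z^n$ is a
quasi-isometric embedding whose image is $C$-contracting for some $C$.

From now on we assume that $\Gamma$ is not virtually cyclic and has a contracting
element. This holds for every finite generating set of a non-elementary
hyperbolic or relatively hyperbolic group, see \cite[Section 1.1]{Yang}.

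A geodesic has an \emph{$(r,g)$-barrier at $t\in\Gamma$} if it passes within
distance $r$ of both $t$ and $tg$. Let $\omega=\lim K_n^{1/n}$. We use the
following results of Yang \cite[Theorems B and C, Lemma 2.14 and
Proposition 2.2]{Yang}. There are an integer $\eps\ge1$ and contracting elements
$z_1,z_2,z_3$ with these properties.
\begin{itemize}
\item[(Y1)] We have $\omega>1$ and $\omega^n\le K_n\le C\omega^n$. (The lower
bound is just submultiplicativity.)
\item[(Y2)] For each $g\in\Gamma$, the elements which are joined to $1$ by some
geodesic with no $(\eps,g)$-barrier have exponential growth rate less than
$\omega$.
\item[(Y3)] Let $N$ be sufficiently large and $\Phi=\{z_1^N,z_2^N,z_3^N\}$. For
any $a,b\in\Gamma$ there is $f\in\Phi$ such that every geodesic from $1$ to $afb$
has an $(\eps,f)$-barrier at $a$.
\item[(Y4)] For every $r$ there is $C(r)$ such that any geodesic with endpoints
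within $r$ of a coset $t\langle z_i\rangle$ is $C(r)$-contracting.
\end{itemize}

\begin{lemma}\label{stable}
For every integer $r\ge1$ there is an integer $r'>2r$ with the following property.
Suppose that a geodesic $\gamma$ has an $(r,f)$-barrier at $t$, where
$f\in\langle z_i\rangle$ and $|f|\ge r'$. Then every geodesic $\gamma'$ whose
endpoints are within $r$ of those of $\gamma$ has an $(r',f)$-barrier at $t$.
\end{lemma}

\begin{proof}
Let $C=C(r)$ and $r'>2C+6r$. Let $\sigma\subset\gamma$ join two points within $r$
of $t$ and $tf$. It is $C$-contracting by (Y4). The endpoints of $\gamma'$ project
to within $2r$ of the respective ends of $\sigma$. The projection of $\gamma'$
thus has diameter at least $|f|-6r>C$, so $\gamma'$ meets the $C$-neighbourhood of
$\sigma$. By contraction, its first and last points in this neighbourhood are
within $2C+2r$ of the two ends of $\sigma$.
\end{proof}

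Put $\eps_1=\eps'$, $\eps_2=\eps_1'$ and $\eps_3=\eps_2'$. Fix $\Phi$ as in (Y3),
with $|f|\ge\eps_3$ for all $f\in\Phi$. A \emph{marker} is a geodesic word
representing an element $bf^{\pm1}b'$, where $f\in\Phi$ and $|b|,|b'|\le\eps_2$.
Markers are non-empty, and a geodesic word contains a marker exactly when its path
has an $(\eps_2,f)$-barrier for some $f\in\Phi$.

\subsection{The Coding}
Order $\Gamma_0$, and order words first by length and then lexicographically. We
denote this order by $\prec$. The least word representing an element is its
\emph{normal form}. The set $\L$ of normal forms is closed under taking subwords
and is in bijection with $\Gamma$. The \emph{cone} of $a\in\L$ is
$\C(a)=\{u:au\in\L\}$. If $v=\C(a)$ and $u\in v$, then $\C(au)$ depends only on
$v$ and $u$, and we say that $u$ \emph{leads from $v$ to $\C(au)$}. The next lemma
adapts Cannon's argument~\cite{Can}.

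\begin{lemma}\label{finite}
The words of $\L$ which end in a marker have only finitely many different cones.
\end{lemma}

\begin{proof}
Let $D=\eps_2+\eps_3$. For such a word $a$ and each $y\in\Gamma$ with $|y|\le2D$,
record the number $|ay|-|a|$, and whether the normal form of $ay$ precedes $a$.
There are finitely many possible records. Let $a,a'$ have the same record. By
symmetry and induction on length, it suffices to show the following: if $u=u's$,
with $s\in\Gamma_0$, $u'\in\C(a)$ and $u\notin\C(a)$, then $u\notin\C(a')$.

Let $x\prec au$ be the normal form of the element $au$. Apply Lemma~\ref{stable}
to the geodesic $au'$. It shows that the path of $x$ passes within $D$ of $a$.
Write $x=x_1x_2$ with $|x_1|=\min(|a|,|x|)$. Then $y=a^{-1}x_1$ satisfies
$|y|\le2D$, and $yx_2=u$ in $\Gamma$. Let $x_1'$ be the normal form of $a'y$. The
word $x_1'x_2$ represents $a'u$.

If the word $x$ is shorter than $au$, then the record shows that $x_1'x_2$ is
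shorter than $a'u$. Otherwise $|x_1|=|a|$, $|x_1'|=|a'|$ and $|x_2|$ is the length
of the word $u$. In this case either $x_1\prec a$, and then $x_1'\prec a'$, or
else $y=1$ and $x_2\prec u$. In every case $x_1'x_2\prec a'u$, so
$u\notin\C(a')$.
\end{proof}

Let $V$ be the finite set consisting of these cones and the \emph{root}
$\L=\C(\emptyset)$. An \emph{edge} from $v\in V$ to $v'\in V$ is a non-empty word
leading from $v$ to $v'$, no proper non-empty prefix of which leads into $V$. A
\emph{tail} at $v$ is a word of $v$ with no non-empty prefix leading into $V$.
Every word of $v$ is uniquely a path of edges followed by a tail.

There may be infinitely many edges. However, a tail contains no marker, and neither
does an edge with its last letter deleted. By (Y2), the number of edges and tails
of length $n$ is $O(\omega_1^n)$ for some $\omega_1<\omega$. We give a word $u$ the
\emph{weight} $m(u)=\omega^{-|u|}$.

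\subsection{Irreducibility}
The graph need not be irreducible, so we single out its maximal components, as
in~\cite{CF}. Let $A(t)$ be the $V\times V$ matrix whose $(v,v')$ entry is the sum
of $t^{|u|}$ over edges $u$ from $v$ to $v'$. It is finite and continuous for
$0\le t<1/\omega_1$. For $t<1/\omega$, the entries of $\sum_jA(t)^j$ are at most
$\sum_nK_nt^n<\infty$. Hence $A(1/\omega)$ has spectral radius at most $1$.

Call a strongly connected component \emph{maximal} if its block in $A(1/\omega)$
has spectral radius $1$. There is at least one, because $\L$ has infinite weight.
Choose a vertex in each maximal component, and let $W$ be the set of chosen
vertices.

For $v\in W$, a \emph{loop} is a word leading from $v$ to $v$. The loops form a free
monoid $\E_v^*$ on the set $\E_v$ of first return loops. We also define:
\begin{itemize}
\item $\A_v$, the words which lead from the root to $v$ and have no proper prefix
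leading into $W$;
\item $\B_v$, the words of $v$ with no non-empty prefix which is a loop;
\item $\O$, the words of $\L$ with no prefix leading from the root into $W$.
\end{itemize}

\begin{lemma}\label{decomp}
For each $v\in W$ we have $\sum_{e\in\E_v}m(e)=1$ and
$\sum_{e\in\E_v}|e|\,m(e)<\infty$. The sets $\A_v,\B_v,\O$ have finite weight.
Moreover, with unique factorization,
\begin{equation}\label{factor}
v=\E_v^*\B_v,\qquad\L=\O\sqcup\bigsqcup_{v\in W}\A_v\,\E_v^*\,\B_v .
\end{equation}
\end{lemma}

\begin{proof}
Formula~\eqref{factor} follows from the definitions. Conjugating a maximal block by
its Perron eigenvector makes it an irreducible stochastic matrix and does not change
the weight of a loop. This gives the first sum.

Deleting $W$ lowers the spectral radius of every maximal block. So the restriction
of $A(t)$ to $V\setminus W$ has spectral radius less than $1$ for some $t>1/\omega$.
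For this $t$, the sum of $t^{|u|}$ converges over the words $u$ which, read from a
given vertex, meet $W$ at most at their ends. This settles the claims about $\E_v$,
$\A_v$ and $\O$.

It also settles the claim about $\B_v$, once we know that no word leads from $v$ to
another vertex $v'\in W$. Suppose that $b$ is a shortest such word. The words in
$\E_v^*\,b\,\E_{v'}^*$ are then normal and uniquely factorized. By what we have
proved, $\sum_{w\in\E_v^*}t^{|w|}\ge c/(1-\omega t)$ as $t\uparrow1/\omega$, and
likewise for $v'$. Thus $\sum K_nt^n\ge c'(1-\omega t)^{-2}$, contrary to (Y1).
\end{proof}

Let $p_v$ be the probability measure which gives mass $m(e)$ to $(e,|e|)$ for each
$e\in\E_v$. Define
$$
F_n^v\varphi=\omega^{-n}\sum_{u\in v,\ |u|=n}u\varphi .
$$
If $\varphi\ge0$, then by~\eqref{factor} the sequence $(F_n^v\varphi)$ is a
supersolution for $p_v$. By (Y1) we have $F_n^v\varphi\le Cs_n\varphi$. For
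$\varphi\in L_1$ the sequence is therefore uniformly integrable, with
$\|F_n^v\varphi\|_1\le C\|\varphi\|_1$.

\subsection{Strict irreducibility}
We first show that the loops at any one vertex of $W$ fill out the group up to
bounded error. For hyperbolic groups, the idea of deducing this from growth
tightness is due to Gou\"ezel, Math\'eus and Maucourant~\cite{GMM}.

\begin{lemma}\label{cover}
For each $v\in W$ there is a finite set $Q\subset\Gamma$ with $\Gamma=Q\,\E_v^*\,Q$.
\end{lemma}

\begin{proof}
It suffices to treat elements $g$ with $|g|$ large. By (Y3), choose $f'\in\Phi$ for
the pair $(g,1)$, and then $f\in\Phi$ for the pair $(1,gf')$. Put $g_1=fgf'$. A
geodesic from $1$ to $g_1$ has an $(\eps,f)$-barrier at $1$. Its part beyond the
point near $f$ has endpoints within $\eps$ of $f$ and $g_1$. By Lemma~\ref{stable}
it therefore has an $(\eps_1,f')$-barrier at $fg$.

Choose $f''\in\Phi$ for the pair $(g_1,g_1^{-1})$, and put $g_2=g_1f''g_1^{-1}$. The
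loops at $v$ have infinite total weight, and hence growth rate $\omega$. By (Y2), the
path of some loop has an $(\eps,g_2)$-barrier at some $t$. Consider its subpath
between the points near $t$ and $tg_2$. By Lemma~\ref{stable}, this subpath passes
within $\eps_1$ of $tg_1$ and of $tg_1f''=tg_2g_1$.

Let $t'$ be $t$ or $tg_2$, according to which of the two is passed first. In either
case the loop has a subpath running forwards from within $\eps_1$ of $t'$ to within
$\eps_1$ of $t'g_1$. By Lemma~\ref{stable} again, this subpath has an
$(\eps_2,f)$-barrier at $t'$ and an $(\eps_2,f')$-barrier at $t'fg$.

It therefore contains two markers, one ending at bounded distance from its start and
the other at bounded distance from its finish. The bounds do not depend on $g$, and
for large $|g|$ the markers occur in this order. The word $u$ between the ends of the
two markers represents $bgb'$ with $|b|,|b'|$ bounded. It leads from one vertex of $V$
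to another, and both lie in the component of $v$. Adding connecting words from a fixed
finite list at its two ends turns $u$ into a loop at $v$.
\end{proof}

\begin{prop}\label{strict}
Each measure $p_v$, $v\in W$, is strictly irreducible.
\end{prop}

\begin{proof}
Let $H$ be the subgroup of $\Gamma$ generated by $\E_v$. By Lemma~\ref{cover},
$\Gamma$ is a finite union of cosets of conjugates of $H$. By B.~H.~Neumann's lemma,
$H$ has finite index. It suffices to show that $\Delta(p_v)$ contains $(1,k)$ for some
$k\ne0$, for then it has finite index in $\Gamma\times\ZZ$.

If not, $\Delta(p_v)$ is the graph of a homomorphism $\chi\colon H\to\ZZ$ with
$\chi(w)=|w|$ for every loop $w$. Let $H_0\subset H$ be normal of finite index in
$\Gamma$. Take $g\in[H_0,H_0]$ and write $g=qwq'$ as in Lemma~\ref{cover}. Then
$wq'q=q^{-1}gq\in[H_0,H_0]$. Hence $q'q\in H$ and $|w|=-\chi(q'q)$. This bounds $|w|$,
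so $[H_0,H_0]$ is finite. But then $\Gamma$ has polynomial growth, contrary to (Y1).
\end{proof}

Fix a normal subgroup $\Gamma'$ of finite index such that
$\Gamma'\times\{0\}\subset\Delta(p_v)$ for all $v\in W$.

\begin{lemma}\label{period}
There is $d\ge1$ such that, for each $r$, the image in $\Gamma/\Gamma'$ of the uniform
measure on $S(dn+r)$ converges to a probability measure $\theta_r$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma/\Gamma'$. The weight of the loops at $v$ of length $n$ which lie in
$\gamma$ is the probability that the random walk on $(\Gamma/\Gamma')\times\ZZ$ with
step law $p_v$ visits $(\gamma,n)$. If $\gamma$ can be reached, the values of $n$ at
which it is visited form a delayed renewal process. By the lattice renewal theorem,
this probability converges along residue classes modulo the span of the process.

Let $d$ be a common multiple of these finitely many spans. By Lemma~\ref{decomp} and
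dominated convergence, $\omega^{-n}\#(S(n)\cap\gamma)$ converges along residue classes
modulo $d$. The sum of these numbers over $\gamma$ is at least $1$, so we may normalize.
\end{proof}

\subsection{An Ergodic Theorem for Groups with a Contracting Element}\label{sec:final}
We can now state and prove the main result. Recall that $\overline\varphi$ is the
conditional expectation of $\varphi$ on the $\Gamma'$-invariant sets.

\begin{introthm}\label{general}
Let $\Gamma$ be a group which is not virtually cyclic, with a finite symmetric
generating set $\Gamma_0$ whose Cayley graph has a contracting element. There are a
normal subgroup $\Gamma'$ of finite index, an integer $d\ge1$, and probability measures
$\theta_0,\dots,\theta_{d-1}$ on $\Gamma/\Gamma'$ such that the following hold for every
measure-preserving action on $(X,\nu)$ and every $\varphi\in L_1(X,\nu)$.
\begin{enumerate}
\item If the action is strongly ergodic, then for $0\le r<d$,
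\begin{equation}\label{limit}
s_{dn+r}\varphi\to\sum_{\gamma\in\Gamma/\Gamma'}\theta_r(\gamma)\,\gamma\overline\varphi
\end{equation}
almost everywhere and in $L_1(X,\nu)$ as $n\to\infty$.
\item If the action satisfies~\eqref{gap}, there is $C=C(\Gamma,\Gamma_0,\kappa)$ such that
$$
\sum_{n\ge0}\nu\{|s_n\varphi|>\lambda\}\le\frac{C\|\varphi\|_1}{\lambda}
\quad\text{for }\lambda>C\|\varphi\|_1 .
$$
In particular, for every $\lambda>0$,
\begin{equation}\label{weak}
\nu\Big\{\sup_n|s_n\varphi|>\lambda\Big\}\le\frac{C\|\varphi\|_1}{\lambda}.
\end{equation}
\item If $\Gamma$ has property {\rm (T)}, then \eqref{limit} and~\eqref{weak} hold with no
assumption on the action, and $C=C(\Gamma,\Gamma_0)$.
\end{enumerate}
\end{introthm}

\begin{proof}
Fix $v\in W$, take $Q$ from Lemma~\ref{cover}, and let $J=2\max_{q\in Q}|q|$. Every
$g\in S(n)$ has the form $qwq'$, where $w$ is a loop whose length is within $J$ of $n$.
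So for $\varphi\ge0$,
\begin{equation}\label{dominate}
s_n\varphi\le\omega^J\sum_{q\in Q}\sum_{|j|\le J}qF^v_{n+j}\psi,
\qquad\psi=\sum_{q'\in Q}q'\varphi .
\end{equation}

\emph{Assertion (i):} Since $\Gamma'$ is normal, conditional expectation commutes with
the action. Apply Propositions~\ref{renewal}(i) and~\ref{strict} to positive and negative
parts. We obtain
\begin{equation}\label{cone}
F_n^v(\varphi-\overline\varphi)\to0\quad\text{almost everywhere}
\end{equation}
for all $\varphi\in L_1$ and $v\in W$. By Lemma~\ref{index},
$\|\overline\varphi\|_\infty\le[\Gamma:\Gamma']\,\|\varphi\|_1$. Applying this
and~\eqref{cone} to $\psi$ in~\eqref{dominate} gives
\begin{equation}\label{limsup}
\limsup_n|s_n\varphi|\le C\|\varphi\|_1\quad\text{almost everywhere}
\end{equation}
for all $\varphi\in L_1$.

Next, by~\eqref{factor},
$$
\omega^{-n}K_n\,s_n\varphi=\sum_{v\in W}\sum_{a\in\A_v}m(a)\,aF^v_{n-|a|}\varphi
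+\sum_{g\in\O,\ |g|=n}m(g)\,g\varphi .
$$
If $\varphi$ is bounded, then \eqref{cone}, Lemma~\ref{decomp} and dominated convergence
in the sum over $a$ show that $s_n(\varphi-\overline\varphi)\to0$ almost everywhere. For
general $\varphi\in L_1$ and any bounded $\varphi'$, it follows from~\eqref{limsup} that
$$
\limsup_n|s_n(\varphi-\overline\varphi)|\le2C\|\varphi-\varphi'\|_1 .
$$
Hence $s_n(\varphi-\overline\varphi)\to0$ almost everywhere, and also in $L_1$ by uniform
integrability. Lemma~\ref{period} identifies the limit of $s_{dn+r}\overline\varphi$.

\emph{Assertion (ii):} The first inequality follows from~\eqref{dominate}, applied to
$|\varphi|$, and Proposition~\ref{renewal}(ii). It implies~\eqref{weak} for
$\lambda>C\|\varphi\|_1$. For smaller $\lambda$, \eqref{weak} is trivial.

\emph{Assertion (iii):} By property (T), all ergodic actions satisfy~\eqref{gap} with the
same $\kappa$. Apply (i) and (ii) on each ergodic component and integrate.
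\end{proof}

When $\Gamma'$ acts ergodically we have $\overline\varphi=\int\varphi\,d\nu$, and all $d$
limits in~\eqref{limit} coincide. This proves Theorem~\ref{main}.

\begin{remark}{\rm
Let $\Gamma$ be a free group or a surface group with its standard generators. By
\cite{NS,BKS} and density, $s_{2n}\varphi$ converges in $L_1$ norm to the conditional
expectation of $\varphi$ on the sets invariant under the words of even length. For a
strongly ergodic action, Theorem~\ref{general} shows that this convergence holds almost
everywhere for every $\varphi\in L_1$. For such actions of surface groups, neither the
Ces\`aro averaging of~\cite{BS} nor the $L\log L$ hypothesis of~\cite{BKS} is needed.}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AE} M.~Ab\'ert and G.~Elek. Dynamical properties of profinite actions.
Ergodic Theory Dynam. Systems 32, 2012. arXiv:1005.3188.

\bibitem{BG} L.~Boccardo and T.~Gallou\"et. Non-linear elliptic and parabolic equations
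involving measure data. J. Funct. Anal. 87, 1989.

\bibitem{BISG} R.~Boutonnet, A.~Ioana and A.~Salehi Golsefidy. Local spectral gap in
simple Lie groups and applications. Invent. Math. 208, 2017.

\bibitem{BB} L.~Bowen and P.~Burton. Failure of the $L^1$ pointwise ergodic theorem for
$PSL_2({\mathbb R})$. arXiv:1901.01299.

\bibitem{BN} L.~Bowen and A.~Nevo. Von Neumann and Birkhoff ergodic theorems for
negatively curved groups. Ann. Sci. \'Ec. Norm. Sup\'er. 48, 2015.

\bibitem{Buf} A.~I.~Bufetov. Convergence of spherical averages for actions of free groups.
Ann. of Math. 155, 2002.

\bibitem{BKK} A.~I.~Bufetov, M.~Khristoforov and A.~Klimenko. Ces\`aro convergence of
spherical averages for measure-preserving actions of Markov semigroups and groups.
arXiv:1101.5459.

\bibitem{BKS} A.~I.~Bufetov, A.~Klimenko and C.~Series. Convergence of spherical averages
for actions of Fuchsian groups. arXiv:1805.11743.

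\bibitem{BS} A.~I.~Bufetov and C.~Series. A pointwise ergodic theorem for Fuchsian groups.
arXiv:1010.3362.

\bibitem{CF} D.~Calegari and K.~Fujiwara. Combable functions, quasimorphisms, and the
central limit theorem. Ergodic Theory Dynam. Systems 30, 2010.

\bibitem{Can} J.~W.~Cannon. The combinatorial structure of cocompact discrete hyperbolic
groups. Geom. Dedicata 16, 1984.

\bibitem{FN} K.~Fujiwara and A.~Nevo. Maximal and pointwise ergodic theorems for
word-hyperbolic groups. Ergodic Theory Dynam. Systems 18, 1998.

\bibitem{GMM} S.~Gou\"ezel, F.~Math\'eus and F.~Maucourant. Entropy and drift in word
hyperbolic groups. Invent. Math. 211, 2018.

\bibitem{JRT} R.~Jones, J.~Rosenblatt and A.~Tempelman. Ergodic theorems for convolutions
of a measure on a group. Illinois J. Math. 38, 1994.

\bibitem{JS} V.~F.~R.~Jones and K.~Schmidt. Asymptotically invariant sequences and
approximate finiteness. Amer. J. Math. 109, 1987.

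\bibitem{Mar} A.~Marrakchi. Strongly ergodic actions have local spectral gap.
arXiv:1707.00438.

\bibitem{NS} A.~Nevo and E.~M.~Stein. A generalization of Birkhoff's pointwise ergodic
theorem. Acta Math. 173, 1994.

\bibitem{Orn} D.~Ornstein. On the pointwise behavior of iterates of a self-adjoint
operator. J. Math. Mech. 18, 1968.

\bibitem{Os} V.~I.~Oseledets. Markov chains, skew products and ergodic theorems for
``general'' dynamic systems. Theory Probab. Appl. 10, 1965.

\bibitem{PS} M.~Pollicott and R.~Sharp. Ergodic theorems for actions of hyperbolic groups.
Proc. Amer. Math. Soc. 141, 2013.

\bibitem{Rota} G.-C.~Rota. An ``Alternierende Verfahren'' for general positive operators.
Bull. Amer. Math. Soc. 68, 1962.

\bibitem{Sch} K.~Schmidt. Amenability, Kazhdan's property T, strong ergodicity and
invariant means for ergodic group-actions. Ergodic Theory Dynam. Systems 1, 1981.

\bibitem{Tao} T.~Tao. Failure of the $L^1$ pointwise and maximal ergodic theorems for the
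free group. Forum Math. Sigma 3, 2015.

\bibitem{Yang} W.~Yang. Statistically convex-cocompact actions of groups with contracting
elements. Int. Math. Res. Not., 2019. arXiv:1612.03648.

\end{thebibliography}
\end{document}
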